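\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\G{\mathbb G}
\renewcommand\P{\mathbb P}
\renewcommand\O{\mathcal O}
\renewcommand\L{\mathcal L}
\newcommand\fo{\mathfrak o}
\newcommand\X{\mathcal X}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\tP{\widetilde P}
\newcommand\tA{\widetilde A}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Pic}{\operatorname{Pic}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{ques}[defn]{Question}
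\numberwithin{equation}{section}

\title[Smooth limits of hypersurfaces]
{\textbf{Smooth limits of hypersurfaces and degenerations of projective space}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth limit of hypersurfaces of dimension at least two lies in the smooth locus of a unique degeneration of the ambient projective space which is not a cone over it. If the limit is not a hypersurface, then the degeneration is swept out by orbits of the additive group ending at one singular point. This reduces Mori's question on hypersurfaces of prime degree to a question on degenerations with isolated singularities, but does not settle it.
\end{abstract}

\maketitle

\section{Introduction}

Put $\fo=\C[[t]]$ and $K=\C((t))$. A \emph{base change} always means a substitution $t=s^e$.
A \emph{smooth polarized family} $(\X,\L)$ is a smooth projective $\fo$-scheme $\X$, with geometrically connected fibers of dimension $n\geq 2$, together with an ample line bundle $\L$.
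We write $(X,L)$ for its central fiber.
If the generic fiber is a hypersurface of degree $d\geq2$ in $\P^{n+1}_K$ polarized by $\O(1)$, we call $(X,L)$ a \emph{smooth limit of hypersurfaces} of degree $d$.

Such a limit need not be a hypersurface. Mori \cite{Mor75} gave examples in every composite degree, and asked the following.

\begin{ques}[Mori]\label{q:mori}
If $n\geq 3$ and $d$ is prime, is every smooth limit of hypersurfaces of degree $d$ a hypersurface?
\end{ques}

Quintic curves and surfaces show that the bound on $n$ is needed \cite{Hor75,Gri85}.
Ottem and Schreieder \cite{OS20} gave a positive answer for $d=5$ and for $(n,d)=(3,7)$.
Catanese and Lee \cite{CL19} studied limits on which the limiting linear system defines a generically finite morphism, and related them to iterations of Mori's construction.

The usual way to produce examples is to degenerate the ambient space and to take a divisor which misses the singular points of the limit.
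In Mori's examples, $\P^{n+1}$ degenerates to a cone over a hypersurface of smaller degree.
Other degenerations were used by DeVleming and Stapleton for plane curves \cite{DS24}, by Chen, Lee and Soo for surfaces in $\P^3$ \cite{CLS26}, and by DeVleming, Li and Torres for complete intersections \cite{DLT26}.
For curves, a converse is conjectured in \cite{DS24}. In higher dimensions one is led to ask the following.

\begin{ques}\label{q:amb}
Does every smooth limit of hypersurfaces come from a degeneration of the ambient space, other than the degeneration to the cone over the limit itself?
\end{ques}

The cone has to be excluded, because every polarized variety is a divisor in its own cone.
In this paper we answer Question \ref{q:amb} affirmatively for all $n\geq2$ and all degrees.
The proof works for any ambient variety.

An \emph{extension} of a smooth projective variety $Y$ is a normal projective variety $W$ which contains $Y$ as an ample Cartier divisor.
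It is \emph{conical} if $W$ is the projective cone over $Y$ and $Y$ is the section at infinity (Definition \ref{d:cone}).
Given an extension $W$ of $\X_K$, an \emph{ambient family} is a normal flat projective $\fo$-scheme $\cP$ with $\cP_K=W$ which contains $\X$ as an ample Cartier divisor, compatibly with $\X_K\subset W$.
Its central fiber $P$ is integral and smooth along $X$, and has finitely many singular points (Lemma \ref{l:basic}).
So the normalization $\tP$ of $P$ is an extension of $X$, and we say that $\cP$ is \emph{conical} if $\tP$ is.

\begin{thm}\label{t:main}
Let $(\X,\cN)$ be a smooth polarized family whose central fiber $(X,N)$ is not $(\P^n,\O(1))$.
Let $W$ be a non-conical extension of $\X_K$ with normal bundle $\cN_K$.
Then, after a base change, there is a non-conical ambient family $\cP$, and it is unique.
\end{thm}

For $W=\P^{n+1}_K$ and $\cN=\L^d$, the hyperplane class specializes to a Weil divisor class $H$ on $\tP$ with $dH\sim X$. In this case we can say more.

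\begin{thm}\label{t:hyp}
Let $(X,L)$ be a smooth limit of hypersurfaces of degree $d$.
Then Theorem \ref{t:main} applies to $W=\P^{n+1}_K$, and exactly one of the following holds.
\begin{enumerate}
\item $(X,L)$ is a hypersurface of degree $d$, and $\cP\cong\P^{n+1}_\fo$.
\item $(X,L)$ is not such a hypersurface, and there are a point $o\in\tP$ at which $H$ is not Cartier and a $\G_a$-action on $\tP$ whose general orbit has closure $C$ with
\[
o\in C,\qquad 0<(H\cdot C)<1.
\]
Every member of $|H|$ is invariant under this action.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:mori}
If $d$ is prime, then $(X,L)$ is a hypersurface if and only if $\tP$ is a cone, that is, a conical extension of some smooth variety.
\end{cor}

We assume nothing about the limiting linear system, the Hilbert function of $(X,L)$, or the singularities of $P$.
We do \emph{not} answer Question \ref{q:mori}.
By Corollary \ref{c:mori}, a positive answer would follow if every degeneration of $\P^{n+1}$, $n\geq3$, with finitely many singular points had a cone as its normalization, and we have not been able to prove this.
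For earlier work on degenerations of projective space, see \cite{Bad86,Man91,HP24,CU26}.
Theorem \ref{t:hyp}(2) should be compared with the rulings on degenerations of $\P^2$ in \cite{Man91}, and with the instability of the tangent sheaf of singular klt degenerations of projective space in \cite{HP24}.

\medskip
\noindent{\bf Outline of the proof.}

An extension is determined by the infinitesimal neighborhoods of the divisor, which form a deformation of negative weight of the punctured affine cone.
This point of view is due to Pinkham \cite{Pin74}; see also \cite{Fuj82,Bad90,CDS20}.
The affine cones over the fibers of $\X$ need not form a flat family, so we work directly with sheaves on $\X$.

Let $f$ be the equation of $\X_K$ in $W$. We try to extend the neighborhoods of $\X_K$ over $\fo$, order by order, so that $\X$ has the equation $F=cf$ for some $c\in K^*$.
The obstruction at order $\nu$ is a torsion class, and dividing $F$ by $t$ multiplies it by $t^\nu$.
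After a base change we can thus divide $F$ by exactly the amount which kills the obstruction.
As in Langton's argument for vector bundles \cite{Lan75}, this minimality is reflected in the central fiber: the neighborhood of $X$ does not split.
Only finitely many orders are obstructed, and the global sections of the resulting formal object define $\cP$.
For $W=\P^{n+1}_K$, the $\G_a$-action comes from a limit of constant vector fields on the affine cone.

\section{Preliminaries}

In this section we collect basic facts on extensions and their infinitesimal neighborhoods.

\subsection{Extensions and ambient families}

\begin{defn}\label{d:cone}
For an extension $W$ of $Y$, put
\[
C(W,Y)=\bigoplus_{j\geq0}H^0(W,\O_W(jY)),
\]
and let $F$ be the element of degree one defining $Y$.
The extension is \emph{conical} if $C(W,Y)$ is a polynomial ring $B[F]$ over a graded subalgebra $B$.
\end{defn}

In the conical case $W\setminus Y=\Spec B$, and the complement of the vertex in $W$ is the total space of a line bundle on $Y$.

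\begin{lem}\label{l:basic}
An ambient family $\cP$ is smooth over $\fo$ along $\X$. Its central fiber $P$ is integral and has finitely many singular points.
\end{lem}

\begin{proof}
Since $\X$ is flat over $\fo$, it cuts out a smooth Cartier divisor on each fiber. This gives the first assertion.
As $\cP$ is normal, $P$ is pure of dimension $n+1$ and has no embedded points.
Every component of $P$ meets the ample divisor $X$, which is connected and lies in the smooth locus. Hence $P$ is integral.
Its singular locus is disjoint from $X$, so it is finite.
\end{proof}

\subsection{Thickenings}

Let $\Lambda$ be one of $\C$, $K$ and $\fo$. Let $Y$ be smooth and projective over $\Lambda$, with geometrically connected fibers of dimension $n\geq2$ and an ample line bundle $N$. Put $\cB=\bigoplus_{j\in\Z}N^j$, and let $F$ be a variable of degree one.

\begin{defn}
A \emph{thickening of order $\nu$} is a sheaf $\cA$ of $\Z$-graded $\Lambda[F]/(F^\nu)$-algebras on $Y$, with an identification $\cA/F\cA=\cB$, which locally has a splitting.
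Here a \emph{splitting} is an isomorphism of graded $\Lambda[F]$-algebras
\[
\sigma:\cB[F]/(F^\nu)\to\cA
\]
which is the identity modulo $F$. We call $\cA$ \emph{split} if it has a global splitting.
\end{defn}

For an extension $W$ of $Y$ with normal bundle $N$, the sheaves
\begin{equation}\label{e:thick}
\bigoplus_{j\in\Z}\O_W(jY)/\O_W((j-\nu)Y),\qquad \nu\geq1,
\end{equation}
are thickenings. Indeed, if $z$ is a local equation of $Y$, then locally $\O_W/(z^\nu)\cong\O_Y[z]/(z^\nu)$ because $Y$ is smooth.
The same applies to $\X$ inside an ambient family.

Let $\cT_\nu$ be the sheaf of $\Lambda$-derivations of $\cB$ of degree $-\nu$. Restricting a derivation to $\O_Y$ gives an exact sequence of vector bundles
\begin{equation}\label{e:atiyah}
0\to N^{-\nu}\to\cT_\nu\to T_{Y/\Lambda}\otimes N^{-\nu}\to0.
\end{equation}
A local section $\xi$ of $\cT_\nu$ acts on every thickening of order $\nu+1$ by the automorphism $1+F^\nu\xi$.
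Let $G_\nu$ be the sheaf of automorphisms of the thickening $\cB[F]/(F^\nu)$. Since $\cB$ is smooth over $\Lambda$, the sequence
\begin{equation}\label{e:aut}
1\to\cT_\nu\to G_{\nu+1}\to G_\nu\to1
\end{equation}
is exact, also on sections over affine open sets.
Thus, for a thickening of order $\nu+1$, the local lifts of a splitting of its truncation to order $\nu$ form a torsor under $\cT_\nu$.
In particular, splittings exist and lift over affine open sets.

\begin{lem}\label{l:van}
Suppose that $\Lambda=\C$ and $(Y,N)\not\cong(\P^n,\O(1))$.
Then $H^0(Y,\cT_\nu)=0$ for all $\nu\geq1$, and $H^1(Y,\cT_\nu)=0$ for $\nu\gg0$.
\end{lem}

\begin{proof}
By Wahl's theorem \cite{Wah83}, if $n\geq2$ and $H^0(Y,T_Y\otimes M^{-1})\neq0$ for an ample line bundle $M$, then $(Y,M)\cong(\P^n,\O(1))$.
Together with \eqref{e:atiyah} this gives the first assertion.
The second follows from \eqref{e:atiyah}, Serre duality and Serre vanishing, as $n\geq2$.
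\end{proof}

\begin{lem}\label{l:split}
Suppose that $\Lambda$ is a field and that $H^0(Y,\cT_\nu)=0$ for all $\nu\geq1$.
An extension $W$ of $Y$ with normal bundle $N$ is conical if and only if all the thickenings \eqref{e:thick} are split.
\end{lem}

\begin{proof}
If $C(W,Y)=B[F]$, then we get splittings by localizing $B[F]/(F^\nu)$ at homogeneous elements of $B$.

Conversely, suppose that splittings exist. By \eqref{e:aut} they are unique, and hence compatible with each other.
Since $W$ is normal, the lemma of Enriques--Severi--Zariski \cite[III.7.8]{Har77} gives
\begin{equation}\label{e:esz}
H^0(W,\O_W(-lY))=H^1(W,\O_W(-lY))=0\qquad(l\gg0).
\end{equation}
So for fixed $j$ and $\nu\gg0$, the space $H^0(W,\O_W(jY))$ is the space of global sections of degree $j$ of \eqref{e:thick}.
The splittings therefore identify $C(W,Y)$ with $\bigl(\bigoplus_{j\geq0}H^0(Y,N^j)\bigr)[F]$.
\end{proof}

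\section{Integral models of thickenings}\label{s:lattice}

We fix $(\X,\cN)$ and $W$ as in Theorem \ref{t:main}. In this section we extend the thickenings of $\X_K\subset W$ over $\fo$, in such a way that they are not all split on the central fiber.

\subsection{Construction}

From now on $\cB$ and $\cT_\nu$ are the sheaves attached to $(\X,\cN)$.
Fix an identification of $\cN_K$ with the normal bundle of $\X_K$, and let $f\in C(W,\X_K)$ be the element of degree one defining $\X_K$.
Let $\cS_\nu$ be the direct image on $\X$ of the thickening \eqref{e:thick} of $\X_K\subset W$.
We may regard it as a thickening with respect to any $F\in K^*f$, and its splittings do not depend on this choice.

\begin{defn}
Let $F\in K^*f$. An \emph{$F$-lattice of order $\nu$} is a subsheaf $\cA\subset\cS_\nu$ which, locally on $\X$, has the form $\sigma\bigl(\cB[F]/(F^\nu)\bigr)$ for a splitting
\[
\sigma:(\cB\otimes_\fo K)[F]/(F^\nu)\to\cS_\nu .
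\]
Its \emph{reduction} is the thickening $\cA/t\cA$ of $X$.
\end{defn}

The only $F$-lattice of order one is $\cB$.

\begin{lem}\label{l:obs}
\begin{enumerate}
\item An $F$-lattice $\cA$ of order $\nu$ has a class
\[
\omega(\cA)\in H^1(\X,\cT_\nu\otimes_\fo K/\fo),
\]
compatible with base change, which vanishes if and only if $\cA$ is the truncation of an $F$-lattice of order $\nu+1$.
\item For each $F$ and $\nu$, there is at most one $F$-lattice of order $\nu$.
\item There is $\nu_0$, depending only on $(X,N)$, such that $\omega(\cA)=0$ whenever $\nu\geq\nu_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Splittings lift locally, so $\cA$ extends locally to order $\nu+1$.
Let $\sigma$ and $\sigma'$ define two local extensions.
Their truncations differ by a section of $G_\nu$ defined over $\fo$, which lifts to $G_{\nu+1}$ by \eqref{e:aut}.
Without changing the two lattices, we may therefore assume that $\sigma'=(1+F^\nu\xi)\circ\sigma$ with $\xi$ a section of $\cT_\nu\otimes K$.
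The lattices then agree if and only if $\xi$ lies in $\cT_\nu$.
So the local extensions of $\cA$ form a torsor under $\cT_\nu\otimes K/\fo$, and we let $\omega(\cA)$ be its class.

The sheaf $\cT_\nu\otimes K/\fo$ is an increasing union of successive extensions of $\cT_\nu|_X$.
By Lemma \ref{l:van}, its $H^0$ vanishes for all $\nu$, and its $H^1$ vanishes for all $\nu$ beyond a bound depending only on $(X,N)$.
This gives (2), by induction on $\nu$, and (3).
\end{proof}

\subsection{Rescaling the equation}

We now compare the lattices for different choices of $F$.

\begin{lem}\label{l:scale}
\begin{enumerate}
\item Let $\cA$ be an $F$-lattice of order $\nu$, let $0\neq c\in\fo$, and put $F'=F/c$.
Then $\cA[F']$ is an $F'$-lattice, and
\[
\omega(\cA[F'])=c^\nu\,\omega(\cA).
\]
If $c$ is not a unit, the reduction of $\cA[F']$ is split.
\item Let $\cA'$ be an $F'$-lattice of order $\nu+1$ with split reduction.
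Then, after the base change $t=s^\nu$, there is an $sF'$-lattice of order $\nu+1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A local splitting which defines $\cA$ also defines $\cA[F']$.
Adjoining $F'$ sends local extensions of $\cA$ to local extensions of $\cA[F']$, and $1+F^\nu\xi=1+F'^{\,\nu}(c^\nu\xi)$. This gives the formula.
If $c\in t\fo$, the map $\cA\to\cA[F']/t\cA[F']$ kills both $t$ and $F$. It thus factors through $\cB/t\cB$, and this gives a splitting.

(2) By \eqref{e:aut} and induction on the order, automorphisms of the split thickening lift from $X$ to $\X$ over affine open sets.
So we can choose local splittings $\sigma_i$ of $\cA'$ which reduce to a given global splitting modulo $t$.
The transition maps $g_{ij}=\sigma_i^{-1}\sigma_j$ are then the identity modulo $t$. For a local section $b$ of $\cB$ we get
\[
g_{ij}(b)=b+t\sum_{l=1}^{\nu}b_lF'^{\,l}=b+\sum_{l=1}^{\nu}s^{\nu-l}b_l\,(sF')^l,\qquad b_l\in\cB.
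\]
Hence $g_{ij}$, and likewise its inverse $g_{ji}$, preserves the subalgebra generated by $\cB$ and $sF'$.
The images of this subalgebra under the $\sigma_i$ glue to an $sF'$-lattice.
\end{proof}

\begin{lem}\label{l:step}
Let $\cA$ be an $F$-lattice of order $\nu$ with $\omega(\cA)\neq0$.
Then, after a base change, there are $F'\in K^*f$ and an $F'$-lattice of order $\nu+1$ whose reduction is not split.
\end{lem}

\begin{proof}
The class $\omega=\omega(\cA)$ is torsion, so its annihilator is $(t^a)$ for some $a\geq1$.
Base changes are flat, so $t^a$ still generates the annihilator after any of them.
Put $t=s^\nu$ and $F'=F/s^a$.
By Lemma \ref{l:scale}(1) we have $\omega(\cA[F'])=s^{a\nu}\omega=0$, so there is an $F'$-lattice $\cA'$ of order $\nu+1$.

Suppose that its reduction is split. Put $s=u^\nu$. By Lemma \ref{l:scale}(2), there is a lattice of order $\nu+1$ for
\[
F''=uF'=F/u^{a\nu-1}.
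\]
By Lemma \ref{l:obs}(2), its truncation to order $\nu$ is $\cA[F'']$. Hence
\[
0=\omega(\cA[F''])=u^{a\nu^2-\nu}\,\omega .
\]
This is impossible, because the annihilator of $\omega$ is generated by $t^a=u^{a\nu^2}$.
\end{proof}

\begin{prop}\label{p:formal}
After a base change, there are $F\in K^*f$ and $F$-lattices $\cA_\nu$ of all orders $\nu\geq1$ such that the reduction of some $\cA_\nu$ is not split.
\end{prop}

\begin{proof}
By Lemma \ref{l:van} and semicontinuity, Lemma \ref{l:split} applies to $\X_K\subset W$.
Since $W$ is not conical, there is $\mu\geq1$ such that $\cS_\mu$ is split and $\cS_{\mu+1}$ is not.
For every $F$, the splitting of $\cS_\mu$ defines an $F$-lattice $\cA$ of order $\mu$.
The obstruction to lifting this splitting is a non-zero class $\kappa_F\in H^1(\X,\cT_\mu)\otimes K$, and $\omega(\cA)$ is its image under the second map of the exact sequence
\[
H^1(\X,\cT_\mu)\to H^1(\X,\cT_\mu)\otimes K\to H^1(\X,\cT_\mu\otimes K/\fo).
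\]
Replacing $F$ by $t^eF$ multiplies $\kappa_F$ by $t^{-e\mu}$.
As $H^1(\X,\cT_\mu)$ is finitely generated over $\fo$, we can choose $F$ with $\omega(\cA)\neq0$.
Lemma \ref{l:step} now gives a lattice of order $\mu+1$ with non-split reduction.

Suppose that we have a lattice of order $\nu$ with non-split reduction.
If its class vanishes, it extends to order $\nu+1$, and the reduction is still not split.
Otherwise we apply Lemma \ref{l:step}.
By Lemma \ref{l:obs}(3), the second case occurs only for $\nu<\nu_0$. So the base and $F$ are changed only finitely many times.
\end{proof}

\section{Proofs of the main theorems}

It remains to pass from lattices to projective schemes.

\begin{lem}\label{l:alg}
Suppose that there are $F$-lattices $\cA_\nu$ of all orders.
Then there is an ambient family $\cP$ such that the thickenings of $X\subset P$ are isomorphic to the $\cA_\nu/t\cA_\nu$.
\end{lem}

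\begin{proof}
The $\cA_\nu$ are truncations of each other by Lemma \ref{l:obs}(2). Their parts of degree $j$ fit into exact sequences
\begin{gather}
0\to\cN^{j-\nu}\xrightarrow{F^\nu}\cA_{\nu+1,j}\to\cA_{\nu,j}\to0,\label{e:a}\\
0\to\cA_{\nu,j-1}\xrightarrow{\ F\ }\cA_{\nu+1,j}\to\cN^j\to0.\label{e:b}
\end{gather}
In particular, their cohomology groups are finitely generated $\fo$-modules.

For $l>0$, Kodaira vanishing gives $H^0(X,N^{-l})=H^1(X,N^{-l})=0$.
Hence $H^0(\X,\cN^{-l})=H^1(\X,\cN^{-l})=0$, and $H^2(\X,\cN^{-l})$ is torsion-free.
By \eqref{e:a}, for $\nu>j$ the map $H^i(\X,\cA_{\nu+1,j})\to H^i(\X,\cA_{\nu,j})$ is bijective for $i=0$, and is injective with torsion-free cokernel for $i=1$.
The rank can drop only finitely many times, so both systems are eventually constant.
Let $S_j$ and $M_j$ be their stable values for $i=0$ and $i=1$, and put $R_j=H^0(\X,\cN^j)$.
Then \eqref{e:b} gives an exact sequence
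\begin{equation}\label{e:long}
0\to S_{j-1}\xrightarrow{F}S_j\to R_j\to M_{j-1}\to M_j\to H^1(\X,\cN^j).
\end{equation}
By Serre vanishing, the maps $M_{j-1}\to M_j$ are surjective for $j\gg0$.
Since the $M_j$ are noetherian, these maps are bijective for $j\gg0$.

Put $S=\bigoplus_j S_j$ and $R=\bigoplus_j R_j$. These are graded algebras with $S_0=\fo$ and $S_j=0$ for $j<0$.
We have shown that $S/FS$ is a subalgebra of $R$ which contains $R_j$ for $j\gg0$.
So $S/FS$ is finitely generated over $\fo$, and hence so is $S$.
Moreover $S$ is torsion-free, and $S\otimes K=C(W,\X_K)$ by \eqref{e:esz}.
Thus $\cP'=\Proj S$ is flat and projective over $\fo$, its generic fiber is $W$, and the zero scheme of $F$ is $\Proj R=\X$.

At each point of $\X$ there are non-vanishing elements of $S$ of two consecutive degrees, and outside $\X$ the element $F$ of degree one does not vanish.
So $\O_{\cP'}(1)$ is an ample line bundle, and $\X$ is an ample Cartier divisor.
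For homogeneous $b\in S$ of positive degree, let $\X_b\subset\X$ be the open set where $b\neq0$. The natural map
\[
S[1/b]/(F^\nu)\to H^0(\X_b,\cA_\nu)
\]
is bijective for $\nu=1$, and hence for all $\nu$ by \eqref{e:b} and induction.
So the thickenings of $\X\subset\cP'$ are the $\cA_\nu$.

As in Lemma \ref{l:basic}, $\cP'$ is smooth over $\fo$ along $\X$.
Its normalization $\cP\to\cP'$ is finite, and is an isomorphism near $\X$ and on the generic fiber.
Therefore $\cP$ is the required ambient family.
\end{proof}

\begin{rem}
If $H^1(X,N^j)=0$ for all $j$, then $P$ is normal.
Indeed, in this case all $M_j$ vanish, so $S/(t,F)$ is the section ring of $(X,N)$ by \eqref{e:long}.
This ring is normal and $t,F$ is a regular sequence, so the graded rings $S/tS$ and $S$ are normal.
\end{rem}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Lemma \ref{l:alg} to the lattices of Proposition \ref{p:formal}.
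Since $\tP\to P$ is an isomorphism near $X$, some thickening of $X\subset\tP$ is not split.
So $\cP$ is not conical, by Lemma \ref{l:split}.

For uniqueness, let $\cP$ be any ambient family.
The line bundles $\O_\cP(\X)|_\X$ and $\cN$ are identified on $\X_K$, and $X$ is irreducible.
So $\O_\cP(\X)|_\X=t^\lambda\cN$ inside $\cN\otimes K$ for some $\lambda\in\Z$.
Put $F=t^{-\lambda}f$. The image of $\bigoplus_jt^{-\lambda j}\O_\cP(j\X)$ in $\cS_\nu$ is an $F$-lattice $\cA_\nu$, whose reduction is the thickening of order $\nu$ of $X\subset P$.

These lattices determine $\cP$. More precisely, we claim that
\begin{equation}\label{e:rec}
t^{-\lambda j}H^0(\cP,\O_\cP(j\X))=\{\,g\in C(W,\X_K)_j \mid g\bmod F^\nu\in\cA_\nu\text{ for all }\nu\,\}.
\end{equation}
The inclusion $\subset$ is clear.
If $g$ is not in the left-hand side, choose $e\geq1$ such that $t^eg$ is in it and has non-zero restriction to $P$.
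Since $P$ is integral, this restriction vanishes to finite order along $X$.
So $t^eg\notin t\cA_\nu$ for large $\nu$, and $g$ is not in the right-hand side.

Now let $\cP$ and $\cP'$ be two non-conical ambient families, with $F$-lattices $\cA_\nu$ and $F'$-lattices $\cA'_\nu$.
We may assume that $F'=F/t^e$ with $e\geq0$.
By Lemma \ref{l:obs}(2) we have $\cA'_\nu=\cA_\nu[F']$ for all $\nu$.
If $e>0$, then all their reductions are split by Lemma \ref{l:scale}(1), and $\cP'$ is conical by Lemma \ref{l:split}.
Hence $e=0$ and $\cA'_\nu=\cA_\nu$. By \eqref{e:rec}, both families are the $\Proj$ of the same subring of $C(W,\X_K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hyp}]
We first note that $\P^{n+1}$ is not a conical extension of a smooth hypersurface $Y$ of degree $d\geq2$.
Otherwise $\P^{n+1}\setminus Y$ would be the spectrum of a regular positively graded ring, that is, an affine space, whereas its Picard group is $\Z/d$.
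Also $(X,L^d)\not\cong(\P^n,\O(1))$. So Theorem \ref{t:main} applies.

If $(X,L)$ is a hypersurface of degree $d$, then $H^1(X,L)=0$, and $\L$ embeds $\X$ in $\P^{n+1}_\fo$.
This is a non-conical ambient family, so it is $\cP$ by uniqueness, and (1) holds.
From now on we assume that $(X,L)$ is not such a hypersurface.

Let $\cP^\circ$ be the smooth locus of $\cP\to\Spec\fo$. Its complement is finite by Lemma \ref{l:basic}.
Extend $\O(1)$ to a line bundle $\cH$ on $\cP^\circ$, and let $H$ be the induced Weil divisor class on $\tP$.
As $P$ and $X$ are integral, we have $\cH^d\cong\O_{\cP^\circ}(\X)$ and $\cH|_\X\cong\L$. Put
\[
E=\bigoplus_{j\geq0}H^0(\cP^\circ,\cH^j),\qquad A=E/tE,\qquad \tA=\bigoplus_{j\geq0}H^0(\tP,\O(jH)).
\]
These algebras are finitely generated because $\X$ is ample. We have $E\otimes K=K[x_0,\dots,x_{n+1}]$ and $A\subset\tA$.
The normal domain $\tA$ is finite over $A$. The two rings have the same fraction field, because $\tP\to P$ is birational and $A_1\neq0$.
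So $\tA$ is the normalization of $A$.

Consider the $\fo$-module
\[
V=\Bigl\{\,\partial\in\bigoplus_{i=0}^{n+1}K\frac{\partial}{\partial x_i}\ \Bigm|\ \partial E\subset E\,\Bigr\}.
\]
It has rank $n+2$ since $E$ is finitely generated, and it is free since it embeds in the dual of $E_1$.
If $\partial E\subset tE$, then $\partial\in tV$.
Thus $V/tV$ is an $(n+2)$-dimensional space of commuting derivations of $A$ of degree $-1$.
In characteristic zero, derivations of a finitely generated domain extend to its normalization \cite{Sei66}. So $V/tV$ acts on $\tA$, and it acts by locally nilpotent derivations because it lowers degrees.

We claim that some non-zero $D\in V/tV$ kills $\tA_1$.
If not, there are a basis $D_0,\dots,D_{n+1}$ of $V/tV$ and elements $y_0,\dots,y_{n+1}\in\tA_1$ with $D_iy_j=\delta_{ij}$.
By Taylor's formula, $\tA$ is then a polynomial ring in the $y_j$ over the common kernel of the $D_i$.
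This kernel is $\C$, since $\dim\tA=n+2$.
Comparing Hilbert functions gives $A=\tA$. So $E$ is a polynomial ring over $\fo$ generated in degree one, and $(X,L)$ is a hypersurface of degree $d$. This contradiction proves the claim.

The derivation $D$ defines an action $(\tau,z)\mapsto\tau\cdot z$ of $\G_a$ on $\Spec\tA$ which fixes every element of $\tA_1$.
Choose $0\neq x\in\tA_1$. Then $xD$ is locally nilpotent of degree zero.
So it defines a $\G_a$-action on $\tP=\Proj\tA$ which preserves every member of $|H|$, and whose general orbits are the images of the orbits of $D$.

Let $g_1,\dots,g_r$ be homogeneous generators of $\tA$, of degrees $e_i\geq1$. Let $\delta_i$ be the largest integer with $D^{\delta_i}g_i\neq0$.
Since $D^{e_i-1}g_i\in\tA_1$, we have $\delta_i<e_i$. Since $D\neq0$, some $\delta_i$ is positive. Thus
\[
h:=\max_i\frac{\delta_i}{e_i}\quad\text{satisfies}\quad 0<h<1 .
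\]
Let $z\in\Spec\tA$ be a point at which $x$ and all the $D^{\delta_i}g_i$ are non-zero.
Then $g_i(\tau\cdot z)$ is a polynomial of degree $\delta_i$ in $\tau$.
Hence, as the real number $\tau$ tends to $+\infty$, the points with coordinates $\tau^{-he_i}g_i(\tau\cdot z)$ converge to a point $z_\infty\neq0$ of $\Spec\tA$, and $g_i(z_\infty)\neq0$ only if $he_i=\delta_i$.
Let $o\in\tP$ be the image of $z_\infty$.
Every homogeneous element of $\tA$ which does not vanish at $o$ has degree $j$ with $hj\in\Z$.
If $H$ were Cartier at $o$, there would be such elements in all large degrees. As $h\notin\Z$, it is not Cartier there.

In particular $o$ is one of the finitely many singular points of $\tP$, and it does not lie on $X$.
It depends continuously on $z$, so it is independent of $z$.
Finally, let $g\in\tA_d$ be the equation of $X$. Since $g(z_\infty)\neq0$, the polynomial $g(\tau\cdot z)$ has degree $hd$.
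The closure $C$ of the image of the orbit of $z$ therefore satisfies $(X\cdot C)=hd$, that is, $(H\cdot C)=h$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:mori}]
If $(X,L)$ is a hypersurface, then $\tP=\P^{n+1}$ is the cone over a hyperplane.

Conversely, let $\tP$ be a conical extension of a smooth variety $Y$. Write $C(\tP,Y)=B[y]$, where $y$ defines $Y$.
Suppose that $(X,L)$ is not a hypersurface.
Then the singular point $o$ of Theorem \ref{t:hyp} is the vertex.
The normal positively graded ring $B$ has trivial Picard group, so $X\sim bY$ for some $b\geq1$.
The complement of $o$ is the total space of a line bundle on $Y$. So on this complement $H$ is the pull-back of a line bundle $H_Y$ on $Y$, and the projection $X\to Y$ is finite of degree $b$. Hence
\[
d=(L^n)=b\,(H_Y^n).
\]
Since $d$ is prime, $b=1$ or $b=d$.

If $b=1$, the equation of $X$ has the form $F=cy+\beta$ with $\beta\in B_1$, and $c\neq0$ because $o\notin X$.
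Then $C(\tP,X)=B[F]$, which contradicts the fact that $\cP$ is not conical.

If $b=d$, then $H-Y$ is a torsion element of $\Pic(\tP\setminus\{o\})=\Pic Y$.
We have $K_{\tP}\sim-(n+2)H$, because the corresponding relation holds on the generic fiber and $P$ is integral.
By adjunction $-K_Y\equiv(n+1)Y|_Y$. So $Y$ is a Fano manifold, and $\Pic Y$ is torsion-free.
Thus $H\sim Y$ is Cartier at $o$, which contradicts Theorem \ref{t:hyp}(2).
\end{proof}

\end{document}
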